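\documentclass{amsart}
\usepackage{amsmath, amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\bS}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PP}{\mathrm{PP}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\pos}{pos}

\begin{document}
\title[Rigidity of piecewise projective groups]{Measure equivalence rigidity of groups of \\ piecewise projective homeomorphisms}
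\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Lodha's finitely presented simple group of homeomorphisms of the circle is superrigid for measure equivalence, and that its free ergodic probability measure preserving actions are determined by their orbits. Superrigidity holds for a large class of groups of piecewise projective homeomorphisms. The class contains Monod's groups over all countable rings that contain an algebraic number outside $\Z$, and we show that the measure equivalence class of such a group determines the ring. We also describe the lattice embeddings of the groups in the class.
\end{abstract}

\maketitle

\section{Introduction}

This paper establishes measure equivalence rigidity for groups of Thompson type, that is, groups of homeomorphisms defined by cutting and pasting. Discrete groups are assumed countable. The following notion is due to Gromov \cite{gromov}.

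\begin{defn}
A \emph{coupling} of discrete groups $G$ and $H$ is a standard non-zero $\sigma$-finite measure space $(\Omega,m)$ with commuting, essentially free, measure-preserving actions of $G$ and $H$, each having a fundamental domain of finite measure. If a coupling exists, $G$ and $H$ are \emph{measure equivalent}. We call $G$ \emph{superrigid} if every discrete group measure equivalent to $G$ is commensurable with it up to finite kernels.
\end{defn}

Furman \cite{furman1} determined the groups measure equivalent to a lattice in a simple Lie group of higher rank. The first infinite superrigid groups were the mapping class groups, by a theorem of Kida \cite{kida}. His method has since been applied to some amalgamated products \cite{kida2}, Torelli groups and surface braid groups \cite{ck}, ${\rm Out}(F_N)$ \cite{gh}, and Higman groups on at least five generators \cite{hh}. In each case an action on a space of negative curvature plays a central role.

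Groups of Thompson type look quite different. Their natural boundary is a circle or a Cantor set, on which they have elements of arbitrarily small support. Rubin's theorem \cite{rubin} recovers this space from the abstract group, and the problem is whether the group can be recovered from its measure equivalence class. We know of no published superrigidity theorem for a group of this kind, or for any infinite simple group. The simple groups of Burger and Mozes \cite{bm}, for instance, are measure equivalent to a product of two free groups.

Let $\bS=\R\cup\{\infty\}$ and $P=\PSL_2(\R)$. Let $\PP$ be the group of orientation-preserving homeomorphisms of $\bS$ that are piecewise in $P$, with finitely many pieces. Thompson's group $T$ consists of those that are piecewise in $\PSL_2(\Z)$ with rational breakpoints; we count $\infty$ as rational.

\begin{defn}
Let $\cP$ be the class of countable groups $G$ with $T\leq G\leq \PP$ such that
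\begin{enumerate}
\item[(A)] $G$ is generated by elements each of which is the identity on some open arc;
\item[(B)] $G$ contains $\PSL_2(\Z[\alpha])$ for some real algebraic number $\alpha\notin\Z$.
\end{enumerate}
\end{defn}

Our main result is that all of these groups are superrigid.

\begin{thm}\label{thm-main}
Let $G\in\cP$ and let $\Lambda$ be a discrete group measure equivalent to $G$. Then there is a homomorphism $\rho\colon\Lambda\to\Homeo(\bS)$ with finite kernel such that $\rho(\Lambda)\cap G$ has finite index in both $\rho(\Lambda)$ and $G$.
\end{thm}

Lodha \cite{lodha} proved that the group $S$ generated by $T$ and the homeomorphism
\[\mathbf{s}(t)=\frac{2t}{1+t}\ \text{ on }[0,1],\qquad \mathbf{s}(t)=\frac{2}{3-t}\ \text{ on }[1,2],\qquad \mathbf{s}(t)=t\ \text{ elsewhere}\]
is finitely presented, infinite and simple. It belongs to $\cP$ (Lemma \ref{lem-examples}).

\begin{cor}\label{cor-lodha}
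The finitely presented simple group $S$ is superrigid. Moreover, if a free ergodic probability measure preserving action of $S$ is orbit equivalent to a free probability measure preserving action of a discrete group $\Lambda$, then $\Lambda\cong S$ and the two actions are conjugate.
\end{cor}

For a subring $A$ of $\R$, Monod \cite{monod1} introduced the group $G(A)$ of homeomorphisms of $\bS$ that are piecewise in $\PSL_2(A)$, with finitely many breakpoints, each fixed by a hyperbolic element of $\PSL_2(A)$. The next theorem gives a continuum of pairwise inequivalent superrigid groups among them.

\begin{thm}\label{thm-class}
Let $A$ and $B$ be countable subrings of $\R$, each containing an algebraic number outside $\Z$. Then $G(A)$ and $G(B)$ are superrigid, and they are measure equivalent if and only if $A=B$.
\end{thm}

\begin{rem}
No integrability of couplings is assumed. The groups $\PSL_2(\Z[\alpha])$ in (B) are not superrigid themselves, since they are lattices in products. Condition (B) is essential to our proof, which does not cover $T$ or the piecewise linear groups.
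\end{rem}

Kida's proof sends every self coupling of a mapping class group equivariantly to the automorphism group of the curve complex. Our results come from the following counterpart. A map $\Phi\colon\Omega\to\Homeo(\bS)$ on a coupling of $G,H\leq\Homeo(\bS)$ is \emph{equivariant} if $\Phi((g,h)\omega)=h\Phi(\omega)g^{-1}$ for all $g\in G$, $h\in H$ and a.e.\ $\omega$.

\begin{thm}\label{thm-coupling}
Let $G\in\cP$, let $H$ be a countable group with $T\leq H\leq\PP$, and let $\Omega$ be a coupling of $G$ and $H$. Then there is an essentially unique equivariant Borel map $\Phi\colon\Omega\to\Homeo(\bS)$. Outside a null set it takes only countably many values, all piecewise projective (possibly reversing orientation).
\end{thm}

The idea we take from \cite{kida} is that commutation and amenability force certain subgroups to fix something on the other side of a coupling, and that whatever they fix canonically is also fixed by their normalizers. We use it in two stages. In Section \ref{sec-boundary}, stabilizers of points of $\bS$ take the place of stabilizers of curves. They fix fields of probability measures on the circle, from which we assemble $\Phi$. Unlike the automorphism group of the curve complex, $\Homeo(\bS)$ is uncountable, so this does not yet give rigidity. In Section \ref{sec-proj} we regard $\PSL_2(\Z[\alpha])$ as a lattice in a product $P\times L$. The factor $L$ fixes a unique field of projective structures, which takes the place of the canonical reduction system and is therefore fixed by $P$. We then show that its cross-ratios are not random.

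Several other ideas are borrowed. A map to $\Homeo(\bS)$ was obtained by Bader, Furman and Sauer \cite{bfs} for integrable couplings of surface groups, also through a maximality property of the orientation cocycle. Lemma \ref{lem-field} combines Monod's lamplighter argument \cite{monod2} with an ergodicity argument in the spirit of Witte and Zimmer \cite{wz}. Passing to $P\times L$ in order to play one factor against the other follows Shalom \cite{shalom}. Bounded numbers of breakpoints were turned into invariant geometric structures, for homomorphisms, in \cite{cornulier} and \cite{lmt}. The deduction of Theorem \ref{thm-main} from Theorem \ref{thm-coupling} is the argument of Furman \cite{furman1} and Monod--Shalom \cite{ms}; see also \cite{bfs}.

As in \cite{furman3} and \cite{kida}, the equivariant map also controls lattice embeddings.

\begin{thm}\label{thm-lattice}
Suppose that $G\in\cP$ is a lattice in a locally compact second countable group $\mathbf{G}$. Then $\mathbf{G}$ has a compact open normal subgroup $K$ such that $K\cap G=\{1\}$ and $KG$ has finite index in $\mathbf{G}$.
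\end{thm}

\section{Preliminaries}

\subsection{Groups of piecewise projective homeomorphisms}

An \emph{arc} is a non-empty connected proper subset of $\bS$. We write $[s,u]$ for the closed arc running in the positive direction from $s$ to $u$, with $[s,s]=\{s\}$. The support of a homeomorphism is the closure of the set of points it moves. For $G\leq\Homeo(\bS)$ and $U\subset\bS$, let $G_U$ be the subgroup of elements with support in $U$. For a finite set $E$, let $G^E=G_{\bS\setminus E}$ be the subgroup of elements that are trivial near $E$. For $h\in\PP$, let $\Br(h)$ be the finite set of points near which $h$ agrees with no element of $P$.

We use the following standard properties of $T$ (see \cite{cfp}).
\begin{enumerate}
\item[(T1)] Any closed arc with distinct rational endpoints can be mapped onto any other by an increasing piecewise $\PSL_2(\Z)$ homeomorphism. In particular, $T$ is transitive on positively ordered $n$-tuples of rational points. Also, if $\tau\in T$ and both $u$ and $\tau u$ lie in an open arc $I$, then $\tau u\in T_Iu$.
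\item[(T2)] $T$ is infinite and simple. It is generated by the subgroups $T_I$, where $I$ runs through any family of open arcs covering $\bS$.
\end{enumerate}
By (T1), any closed arc can be moved into any open arc by an element of $T$. Hence a group $G\geq T$ satisfying (A) is generated by $T$ and $G_I$, for each open arc $I$.

Let $\alpha\notin\Z$ be a real algebraic number and put $\Gamma=\PSL_2(\Z[\alpha])$. Since $\Z[\alpha]$ is dense in $\R$, the group $\Gamma$ is dense in $P$. Let $\mathcal{V}$ consist of the archimedean places of $k=\mathbb{Q}(\alpha)$ and the finite places at which $\alpha$ is not integral. Then $|\mathcal{V}|\geq2$, and $\Z[\alpha]$ contains a non-zero ideal of its integral closure, the ring of $\mathcal{V}$-integers. By the theorem of Borel and Harish-Chandra \cite{borel}, $\Gamma$ embeds diagonally as a lattice in
\begin{equation}\label{eq-M}
M=P\times L,
\end{equation}
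where $L$ is the product of the groups $\PSL_2(k_v)$ over the places $v\in\mathcal{V}$ other than the given real one. The group $L$ is not amenable.

\begin{lem}\label{lem-examples}
The class $\cP$ contains $S$, and it contains $G(A)$ for every countable subring $A\subset\R$ containing an algebraic number $\alpha\notin\Z$.
\end{lem}

\begin{proof}
The group $S$ satisfies (A) by (T2). Let $y$ be the map equal to $2t$ on $[0,\infty]$ and to $t$ elsewhere. For a Farey arc $I=\gamma[0,\infty]$, with $\gamma\in\PSL_2(\Z)$, put $y_I=\gamma y\gamma^{-1}$. Then $\mathbf{s}=y_{[0,1]}y_{[1,2]}^{-1}$. Conjugating by $T$ and using (T1), we get $Sy_I=Sy_J$ whenever the Farey arcs $I$ and $J$ meet in exactly one point, a common endpoint. The chain $[0,\infty]$, $[\infty,-1]$, $[-1,0]$, $[0,1]$, $[\infty,0]$ shows that $S$ contains $y_{[0,\infty]}y_{[\infty,0]}^{-1}$, which is the map $t\mapsto2t$. So $S$ contains $t\mapsto-1/t$ and all the maps $t\mapsto t+2^{-n}$. These generate $\PSL_2(\Z[1/2])$.

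Now consider $G(A)$, which clearly satisfies (B). By Dirichlet's theorem $\Z[\alpha]$ has a unit of infinite order. Thus $\infty$, and hence every rational point, is fixed by a hyperbolic element of $\PSL_2(A)$, and $T\leq G(A)$. Let $N\geq T$ be the subgroup generated by the elements of $G(A)$ that are the identity on some open arc. A hyperbolic element of $\PSL_2(A)$ lies in $N$, since we can cut it at its fixed points. Every $\gamma\in\PSL_2(A)$ has a hyperbolic multiple $\gamma\delta$ with $\delta\in\PSL_2(\Z)$, so $\PSL_2(A)\leq N$. Each element of $G(A)$ agrees on an open arc with an element of $\PSL_2(A)$. Hence $N=G(A)$.
\end{proof}

\subsection{Invariant measures and invariant vectors}

Part (ii) of the next lemma is the strong ICC property of \cite{bfs}.

\begin{lem}\label{lem-random}
{\rm (i)} A random closed subset of $\bS$ with $T$-invariant law is almost surely $\emptyset$ or $\bS$.

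{\rm (ii)} A random homeomorphism of $\bS$ whose law is invariant under conjugation by $\PSL_2(\Z)$ is almost surely the identity.
\end{lem}

\begin{proof}
(i) By (T1), the probability that the set meets a closed arc with distinct rational endpoints does not depend on the arc. So almost surely, if the set meets such an arc $I$, it meets all such subarcs of $I$ and hence contains $I$. Thus it is open.

(ii) Let $\gamma\in\PSL_2(\Z)$ be hyperbolic, with repelling point $p$ and attracting point $p'$. By Poincar\'e recurrence, almost every $\theta$ is a limit of $\gamma^{n}\theta\gamma^{-n}$ along a sequence $n\to\infty$. If $\theta(p)\neq p$, then $\gamma^{n}\theta\gamma^{-n}(t)\to p'$ for all $t\neq p'$, which is absurd. So $\theta$ fixes all such points $p$, and they are dense.
\end{proof}

The following is a form of Mautner's phenomenon.

\begin{lem}\label{lem-mautner}
For every unitary representation of $T$ on a separable Hilbert space, there is a countable set $D_0\subset\bS$ with the following property: if $E$ is a finite set disjoint from $D_0$, then every $T^E$-fixed vector is $T$-fixed.
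\end{lem}

\begin{proof}
We may assume that there is no non-zero $T$-fixed vector. Let $E,E'$ be disjoint non-empty finite sets, let $v$ be $T^E$-fixed, and let $w$ be the projection of $v$ to the space of $T^{E'}$-fixed vectors. We claim that $w=0$.

Let $U$ be a union of open arcs, one around each point of $E'$, whose closures are pairwise disjoint and miss $E$. Fix $\tau\in T_U$ and $\varepsilon>0$. The vector $w$ lies in the closed convex hull of $T^{E'}v$, so it is within $\varepsilon$ of a finite convex combination $w'$ of vectors $g_iv$ with $g_i\in T^{E'}$. Choose an open set $U'$ with $E'\subset U'\subset U$ on which all $g_i$ are trivial. The group $T_{U'}$ fixes $v$ and commutes with each $g_i$, so it fixes $w'$. By (T1) there is $\sigma\in T^{E'}$ with $\sigma(\supp\tau)\subset U'$. Since $\sigma w=w$,
\[\|\tau w-w\|=\|\sigma\tau\sigma^{-1}w-w\|<2\varepsilon.\]
Hence $w$ is fixed by $T_U$ and by $T^{E'}$. By (T2) it is $T$-fixed, and the claim follows.

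Thus disjoint finite sets give orthogonal spaces of fixed vectors. Take a maximal family of pairwise disjoint finite sets $E$ for which this space is non-zero. It is countable, and its union serves as $D_0$.
\end{proof}

\subsection{Couplings}

Let $(\Omega,m)$ be a coupling of $G$ and $H$. Fix a fundamental domain $X$ for $H$, and scale $m$ so that $\mu=m|_X$ is a probability measure. For $g\in G$ and $x\in X$, let $c(g,x)$ be the element of $H$ such that $g\cdot x:=(g,c(g,x))x$ lies in $X$. This defines a measure-preserving action of $G$ on $X$ and a cocycle $c\colon G\times X\to H$. If $\cA$ is a countable $H$-set, $G$ acts on $X\times\cA$ by $g(x,a)=(g\cdot x,c(g,x)a)$. This action preserves the product of $\mu$ and counting measure, which we also denote by $m$. For $\cA=H$ we recover the $G$-space $\Omega$.

\section{A boundary map for a coupling}\label{sec-boundary}

This section does not use projective structures or condition (B).

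\begin{thm}\label{thm-boundary}
Let $G$ and $H$ be countable groups of orientation-preserving homeomorphisms of $\bS$, both containing $T$, and suppose that $G$ satisfies {\rm (A)}. Then every coupling $\Omega$ of $G$ and $H$ has an essentially unique equivariant Borel map $\Phi\colon\Omega\to\Homeo(\bS)$.
\end{thm}

We keep these assumptions throughout the section. A \emph{field} is an $H$-equivariant Borel map $\nu\colon\Omega\to\Prob(\bS)$, up to null sets. By restriction to $X$, the fields form a weak$^*$ compact convex subset $\cK$ of the dual of $L^1(X,C(\bS))$. The group $G$ acts on $\cK$ by $(g\nu)(\omega)=\nu(g^{-1}\omega)$, and this is the restriction of a dual isometric action.

\begin{lem}\label{lem-field}
For every $\xi\in\bS$, the group $G^{\{\xi\}}$ fixes a field.
\end{lem}

\begin{proof}
By compactness of $\cK$, it suffices to show that $A=G_J$ fixes a field for each closed arc $J$. Choose $\tau\in T$ such that the arcs $\tau^nJ$, $n\in\Z$, are pairwise disjoint. Then the wreath product $W=A\wr\Z$ maps to $G$, with the generator of $\Z$ going to $\tau$. Give $A$ a probability measure of full support and put $Z=A^{\Z}$. The natural action of $W$ on $Z$ is non-singular and amenable in Zimmer's sense \cite[Section 2]{monod2}, and the generator of $\Z$ acts as a Bernoulli shift. By amenability there is a $W$-equivariant Borel map $z\mapsto\psi_z$ from $Z$ to $\cK$. We show that it is essentially constant; its value is then fixed by $A$.

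The field $\nu=\int\psi_z\,dz$ is fixed by $\tau$. So $\tau$, acting through the cocycle $c$, preserves the probability measure $\int\delta_x\otimes\nu(x)\otimes\nu(x)\,d\mu(x)$ on $X\times\bS^2$. The function
\[(z,x,s,u)\mapsto\psi_z(x)([s,u])\]
is invariant for the product of this system with the Bernoulli shift. The shift is weakly mixing, so the function does not depend on $z$. Integrating over $z$, we find that for a.e.\ $(z,x)$,
\[\psi_z(x)([s,u])=\nu(x)([s,u])\quad\text{for }\nu(x)\otimes\nu(x)\text{-a.e. }(s,u).\]
Let $I$ be an arc with $\nu(x)(I)>2\varepsilon>0$. The pairs $(s,u)$ with $[s,u]\subset I$ and $\nu(x)(I\setminus[s,u])<2\varepsilon$ form a set of positive measure. It follows that $\psi_z(x)(I)\geq\nu(x)(I)$ for every arc $I$. Applying this to complements gives $\psi_z(x)=\nu(x)$.
\end{proof}

Let $D_0$ be given by Lemma \ref{lem-mautner} for the representation of $T$ on $L^2(X)$. By Baire's theorem, we can choose $\xi\in\bS\setminus GD_0$ which is not on the boundary of the fixed point set of any $g\in G$. The stabilizer of $\xi$ is then $G^{\{\xi\}}$. Put $O=G\xi$. Lemma \ref{lem-field} gives fields $\nu_s$, $s\in O$, with $g\nu_s=\nu_{gs}$.

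Let $\ori\colon\bS^3\to\{-1,0,1\}$ be the orientation cocycle. For $s_0,s_1,s_2\in O$ put
\[e(s_0,s_1,s_2)(\omega)=\int\ori\ d\nu_{s_0}(\omega)\,d\nu_{s_1}(\omega)\,d\nu_{s_2}(\omega).\]
This is an $H$-invariant function on $\Omega$, and thus an element of $L^\infty(X)$. The map $e$ is alternating and $G$-equivariant.

\begin{lem}\label{lem-e0}
There is a $G\times H$-invariant function $e_0$ on $\Omega$ such that $e(s_0,s_1,s_2)=\ori(s_0,s_1,s_2)\,e_0$ for all $s_0,s_1,s_2\in O$.
\end{lem}

\begin{proof}
The function $e(s_0,s_1,s_2)$ is fixed by $G^E$, where $E=\{s_0,s_1,s_2\}$. As $E$ misses $D_0$, it is fixed by $T$. By (A), the groups $T$ and $G^E$ generate $G$, so it is fixed by $G$. Hence $e$ is constant on $G$-orbits of triples.

It remains to see that $G$ is transitive on positively ordered triples in $O$. This follows, by moving one point at a time, if $G_I$ is transitive on $O\cap I$ for every open arc $I$. For $s\in O$, choose $\tau\in T$ with $\tau s\in I$ and put $f(s)=G_I\tau s$. By (T1), $f(s)$ does not depend on $\tau$. Suppose that $g\in G$ is supported in a closed arc $J$ and $s\in J$. Choosing $\tau$ with $\tau J\subset I$, we get $\tau g\tau^{-1}\in G_I$, and hence $f(gs)=f(s)$. This also holds for $s\notin J$. By (A), $f$ is constant, as required.
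\end{proof}

The next lemma is where we use that $G$ has finite covolume in $\Omega$.

\begin{lem}\label{lem-max}
We have $|e_0|=1$ almost everywhere.
\end{lem}

\begin{proof}
Choose a $G$-equivariant Borel map $s\colon\Omega\to O$, for example one equal to $\xi$ on a fundamental domain for $G$. For $h\in H$ put
\[\lambda_h(\omega)=\nu_{s(h^{-1}\omega)}(\omega)=h\lambda_1(h^{-1}\omega).\]
These maps are $G$-invariant. The group $H$ preserves the normalized measure on $\Omega/G$. So if $\bar\lambda\in\Prob(\bS)$ is the average of $\lambda_1$ over $\Omega/G$, the average of $\lambda_h$ is $h\bar\lambda$.

Take disjoint, positively ordered open arcs $I_0,I_1,I_2$ and $\varepsilon>0$. By (T1) there are $h_i\in T\leq H$ with $h_i\bar\lambda(I_i)>1-\varepsilon$. Lemma \ref{lem-e0} gives, almost everywhere,
\[|e_0(\omega)|\geq\int\ori\ d\lambda_{h_0}(\omega)\,d\lambda_{h_1}(\omega)\,d\lambda_{h_2}(\omega)\geq1-2\sum_{i=0}^2\bigl(1-\lambda_{h_i}(\omega)(I_i)\bigr).\]
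So the average of $|e_0|$ over $\Omega/G$ is at least $1-6\varepsilon$. Since $|e_0|\leq1$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-boundary}]
Fix a generic $\omega$ and suppose that $e_0(\omega)=1$. The other case is the same, with the orientation of the target reversed. Independent samples $t_s$ from the measures $\nu_s(\omega)$, $s\in O$, are almost surely distinct and in the same cyclic order as the points $s$.

Put $C_s=\supp\nu_s(\omega)$. Given $s\neq s'$, choose points of $O$ so that $(s,u_1,u_2,s',v_1,v_2)$ is positively ordered. For typical samples we have $C_s\subset[t_{v_2},t_{u_1}]$ and $C_{s'}\subset[t_{u_2},t_{v_1}]$. Thus the sets $C_s$ are pairwise disjoint, and any choice of one point from each gives a map $O\to\bS$ that strictly preserves the cyclic order.

The set $O$ is dense. For $u\in\bS$, as $s\in O\setminus\{u\}$ decreases to $u$, the sets $C_s$ therefore converge monotonically to a point, which we call $\Phi(\omega)(u)$. The map $\Phi(\omega)\colon\bS\to\bS$ strictly preserves the cyclic order, it depends measurably on $\omega$, and $\Phi((g,h)\omega)=h\Phi(\omega)g^{-1}$. The closure of its image defines an $H$-equivariant map from $\Omega/G$ to the non-empty closed subsets of $\bS$. By Lemma \ref{lem-random} (i) the image is dense, so $\Phi(\omega)$ is a homeomorphism.

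If $\Phi'$ is another equivariant map, then $\Phi'\Phi^{-1}$ is defined on $\Omega/G$ and is equivariant for conjugation by $H$. It is the identity by Lemma \ref{lem-random} (ii).
\end{proof}

\section{Invariant projective structures}\label{sec-proj}

We now prove Theorem \ref{thm-coupling}. Let $G$, $H$ and $\Omega$ be as in that theorem, let $\Gamma=\PSL_2(\Z[\alpha])\leq G$, and let $\Phi$ be given by Theorem \ref{thm-boundary}. The set where $\Phi$ reverses orientation is invariant, and on that set we may replace $H$ by its conjugate under $t\mapsto-t$. So we assume that $\Phi$ preserves orientation. Writing $\Phi_x=\Phi(x)$ for $x\in X$ and discarding an invariant null set, we have
\begin{equation}\label{eq-Phi}
\Phi_{g\cdot x}\circ g=c(g,x)\circ\Phi_x\qquad(g\in G,\ x\in X).
\end{equation}

\subsection{Projective structures and their stabilizers}

Let $D$ be a countable $H$-invariant subset of $\bS$ containing $\Br(h)$ for all $h\in H$. A \emph{chart} at a point $d$ is the germ at $d$ of an element of $\PP$, taken modulo composition on the left with $P$. The \emph{standard} chart is the class of the identity. An element $h\in H$ sends the chart $[f]$ at $d$ to the chart $[fh^{-1}]$ at $hd$. Let $\cE$ be the countable set of $H$-translates of standard charts at points of $D$.

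Let $\cQ$ be the set of families $a=(a_d)_{d\in D}$, where $a_d\in\cE$ is a chart at $d$ and all but finitely many $a_d$ are standard. This is a countable $H$-set. Together with the standard charts outside $D$, each $a\in\cQ$ defines a projective structure on the circle. Write $o\in\cQ$ for the standard structure, and put $\delta(a,b)=\{d\in D:a_d\neq b_d\}$. Then $\delta(o,h^{-1}o)=\Br(h)$. In the same way, a \emph{punctured structure} is a pair consisting of a non-empty finite set $E\subset D$ and such a family indexed by $D\setminus E$.

Continuing a chart of $a\in\cQ$ along the universal cover $\tilde\bS$ gives a local homeomorphism $f\colon\tilde\bS\to\bS$, the \emph{developing map}. It is unique up to composition on the left with $P$. The generating deck transformation changes $f$ by an element of $P$, the \emph{holonomy}. When the holonomy is trivial, $f$ descends to an orientation-preserving covering map $\bS\to\bS$. We fix one such covering map $f_a$ for each $a$ with trivial holonomy.

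\begin{lem}\label{lem-stab}
The stabilizer in $H$ of a punctured structure is amenable. So is the stabilizer of an element of $\cQ$ with non-trivial holonomy.
\end{lem}

\begin{proof}
In the first case, a subgroup of finite index fixes $E$ pointwise. By analytic continuation on each component of $\bS\setminus E$, its elements are determined by their germs at $E$. The group of germs of elements of $\PP$ fixing a given point embeds in a product of two affine groups, and so is solvable.

In the second case, consider the group of all lifts $\tilde h$ to $\tilde\bS$ of elements of the stabilizer. The relation $f\tilde h=pf$ defines a homomorphism $\tilde h\mapsto p$ into the centralizer of the holonomy in $P$, which is abelian. The kernel acts freely on the line $\tilde\bS$, so it is abelian by H\"older's theorem.
\end{proof}

We induce from $\Gamma$ to the group $M=P\times L$ of \eqref{eq-M}. Write $n_P$ for the first coordinate of $n\in M$. Choose a Borel set $\mathcal{D}$ of representatives for $\Gamma\backslash M$, and give $Y=\mathcal{D}\times X$ the product probability measure. For $n\in M$ and $y=(k,x)\in Y$, let $\gamma\in\Gamma$ be determined by $\gamma kn^{-1}\in\mathcal{D}$, and put
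\[ny=(\gamma kn^{-1},\gamma\cdot x),\qquad \hat c(n,y)=c(\gamma,x),\qquad\Psi_y=\Phi_x\circ k_P.\]
This gives a measure-preserving action of $M$ on $Y$ and a cocycle $\hat c\colon M\times Y\to H$. By \eqref{eq-Phi},
\begin{equation}\label{eq-Psi}
\Psi_{ny}\circ n_P=\hat c(n,y)\circ\Psi_y.
\end{equation}
A map $a$ from $Y$ to an $H$-space is \emph{$L$-equivariant} if, for each $l\in L$, we have $a_{ly}=\hat c(l,y)a_y$ for a.e.\ $y$.

\begin{lem}\label{lem-tempered}
Let $\cA$ be a countable $H$-set with amenable stabilizers.
\begin{enumerate}
\item[(i)] There is no $L$-equivariant Borel map to $\cA$ from an $L$-invariant subset of $Y$ of positive measure.
\item[(ii)] If $E\subset X\times\cA$ has finite measure and $U$ is a neighborhood of $1$ in $P$, then $\inf_{\gamma\in\Gamma\cap U}m(E\cap\gamma E)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For an amenable subgroup $B\leq H$, F\o lner sets of $B$ give isometries $\ell^2(H/B)\to\ell^2(H)$ that asymptotically intertwine the actions of $H$. Applying them over each point of $X$, we see that the representation $\pi$ of $\Gamma$ on $L^2(X\times\cA)$ is weakly contained in $L^2(X\times H)=L^2(\Omega)$. The latter is a multiple of the regular representation of $\Gamma$.

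(i) The representation of $M$ on $L^2(Y\times\cA)$ is induced from $\pi$. Weak containment is preserved by induction and restriction \cite[Appendix F]{bhv}, so its restriction to $L$ is weakly contained in the regular representation. As $L$ is not amenable, there is no non-zero $L$-fixed vector. The indicator function of the graph of an equivariant map would be one.

(ii) Every dense subgroup of $P$ contains a dense free subgroup \cite{bg}. So $\Gamma$ contains pairs $u,v$ that freely generate a free group and are arbitrarily close to $1$. For given $k$, we may thus assume that the free family $\gamma_i=u^ivu^{-i}$, $1\leq i\leq k$, lies in $U$. By Kesten's formula \cite{kesten} and weak containment, the operator $\frac1{2k}\sum_i(\pi(\gamma_i)+\pi(\gamma_i)^{-1})$ has norm at most $\sqrt{2k-1}/k$. Hence $m(E\cap\gamma_iE)\leq m(E)\sqrt{2k-1}/k$ for some $i$.
\end{proof}

\subsection{The canonical structure}

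For $n\in M$ and $y\in Y$, put $B(n,y)=\Psi_y^{-1}(\Br\hat c(n,y))$. We first show that the number of breakpoints stays bounded along $L$.

\begin{lem}\label{lem-tight}
For each $\varepsilon>0$ there is an integer $j$ such that, for all $l\in L$, the set $\{y\in Y:|B(l,y)|\geq j\}$ has measure less than $\varepsilon$.
\end{lem}

\begin{proof}
Each of the three sets $\Br(h)$, $h^{-1}\Br(h')$ and $\Br(h'h)$ is contained in the union of the other two. By \eqref{eq-Psi}, the same holds for $B(n,y)$, $n_P^{-1}B(n',ny)$ and $B(n'n,y)$. Applying this to both sides of $pl=lp$, for $p\in P$ and $l\in L$, we obtain
\begin{equation}\label{eq-commute}
|B(l,py)\,\triangle\,pB(l,y)|\leq|B(p,y)|+|B(p,ly)|.
\end{equation}
The distribution of each term on the right does not depend on $l$.

Suppose that the lemma fails for some $\varepsilon$, and choose $l_j\in L$ with $|B(l_j,y)|\geq j$ on a set of measure at least $\varepsilon$. For a finite set $B\subset\bS$, let $\beta_j(B)$ be counting measure on $B$ divided by $j+|B|$. In total variation,
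\[\|\beta_j(B)-\beta_j(B')\|\leq2\min\{1,|B\triangle B'|/j\}.\]
The measure $\sigma_j=\int_Y\beta_j(B(l_j,y))\,dy$ has mass between $\varepsilon/2$ and $1$. By \eqref{eq-commute}, $\|p\sigma_j-\sigma_j\|\to0$ for every $p\in P$. A weak$^*$ limit point of $(\sigma_j)$ is then a non-zero finite $P$-invariant measure on $\bS$, and there is no such measure.
\end{proof}

\begin{prop}\label{prop-structure}
There is a Borel map $a\colon X\to\cQ$ such that, for a.e.\ $x$, the structure $a_x$ has trivial holonomy and $a_{\gamma\cdot x}=c(\gamma,x)a_x$ for all $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
Identify $b\in\cQ$ with the indicator function $1_b$ of $\{b_d:d\in D\}\subset\cE$. This embeds $\cQ$ in the affine Hilbert space $\mathfrak{A}=1_o+\ell^2(\cE)$, on which $H$ acts by isometries, and $\|1_b-1_{b'}\|^2=2|\delta(b,b')|$.

We first find an $L$-equivariant map $Y\to\mathfrak{A}$. By Schoenberg's theorem, for each $j\geq1$ there are a unitary representation of $H$ on a separable Hilbert space $\mathcal{F}_j$ and an equivariant family of unit vectors $(u_b)_{b\in\cQ}$ with
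\[\langle u_b,u_{b'}\rangle=\exp(-|\delta(b,b')|/j).\]
Let $L$ act on $L^2(Y,\mathcal{F}_j)$ through $\hat c$. The constant function $u_o$ has matrix coefficient $l\mapsto\int_Y\exp(-|B(l,y)|/j)\,dy$. By Lemma \ref{lem-tight}, this tends to $1$ uniformly on $L$ as $j\to\infty$. So there are $L$-fixed vectors $\eta_j$ with $\|\eta_j-u_o\|\to0$. The set
\[A_j(y)=\{b\in\cQ:\|\eta_j(y)-u_b\|<1/2\}\]
is bounded in $\mathfrak{A}$ and depends $L$-equivariantly on $y$. It is non-empty on a set whose measure tends to $1$. Let $w_y\in\mathfrak{A}$ be the circumcenter of the first non-empty $A_j(y)$. Then $w$ is Borel and $L$-equivariant.

Let $E_y$ be the set of $d\in D$ at which there is not exactly one chart where $w_y>1/2$. For $d\notin E_y$, let $\hat a_{y,d}$ be that chart. Since $w_y-1_o\in\ell^2(\cE)$, the set $E_y$ is finite and all but finitely many $\hat a_{y,d}$ are standard. On the set where $E_y\neq\emptyset$, this gives an $L$-equivariant map to the punctured structures. That set is null by Lemmas \ref{lem-stab} and \ref{lem-tempered} (i). So we have an $L$-equivariant map $\hat a\colon Y\to\cQ$. By the same two lemmas, $\hat a_y$ has trivial holonomy almost everywhere.

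This map is unique. Indeed, if $\hat b$ is another one, then wherever $\hat a_y\neq\hat b_y$ we can puncture $\hat a_y$ along $\delta(\hat a_y,\hat b_y)$, and the two lemmas apply again. For $p\in P$, the map $y\mapsto\hat c(p,y)^{-1}\hat a_{py}$ is $L$-equivariant because $p$ commutes with $L$. Hence it equals $\hat a$, and $\hat a$ is $M$-equivariant.

Extend $\hat a$ from $\mathcal{D}\times X$ to $M\times X$ by the rule $\hat a_{(\gamma k,\gamma\cdot x)}=c(\gamma,x)\hat a_{(k,x)}$. Then $M$-equivariance says that the extension is essentially invariant under each right translation of the first variable. By Fubini's theorem it depends only on $x$, and this is the required map $a$.
\end{proof}

\subsection{Elements with small support}

We next study the failure of $a$ to be equivariant under $G$. The map $\pos\colon X\times D\to\bS$ given by $\pos(x,d)=\Phi_x^{-1}(d)$ is $G$-equivariant by \eqref{eq-Phi}. For $g\in G$, put
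\[\Delta(g)=\{(x,d)\in X\times D:d\in\delta(a_x,\,c(g,x)^{-1}a_{g\cdot x})\}.\]
This set has finite fibers over $X$, though its measure may be infinite. Each of $\Delta(g)$, $g^{-1}\Delta(h)$ and $\Delta(hg)$ is contained in the union of the other two, and $\Delta(\gamma)=\emptyset$ for $\gamma\in\Gamma$. It follows that
\begin{align}
\Delta(\gamma h\gamma^{-1})&=\gamma\Delta(h)&&\text{for }\gamma\in\Gamma,\ h\in G,\label{eq-conj}\\
\Delta(g)&\subset\Delta(h)\cup g^{-1}\Delta(h)\cup h^{-1}\Delta(g)&&\text{if }gh=hg.\label{eq-comm}
\end{align}
The map $(x,d)\mapsto(x,a_x,d)$ embeds $X\times D$ in $X\times(\cQ\times D)$, $\Gamma$-equivariantly. By Lemma \ref{lem-stab}, the $H$-set $\cQ\times D$ has amenable stabilizers. So Lemma \ref{lem-tempered} (ii) applies to subsets of $X\times D$.

\begin{prop}\label{prop-local}
If $g\in G$ is the identity on an open arc $J$, then $\Delta(g)\cap\pos^{-1}(J)$ is null.
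\end{prop}

\begin{proof}
Suppose not. Then there are a closed arc $I\subset J$ and a Borel set $E\subset\Delta(g)\cap\pos^{-1}(I)$ of measure $\varepsilon>0$ that meets each fiber over $X$ at most once. Choose an open arc $I'\supset I$ with closure in $J$, and $h_0\in T_J$ such that the arcs $h_0^jI'$, $j\geq0$, are pairwise disjoint. Let $U$ be a neighborhood of $1$ in $P$ such that $p^{-1}I\subset I'$ and $p(\supp h_0)\subset J$ for all $p\in U$.

Fix $k\geq1$ and put $F=\bigcup_{j=1}^k\Delta(h_0^j)$. The fibers of $F$ are finite. So there is $X_0\subset X$ with $\mu(X\setminus X_0)<\varepsilon/8$ such that the part $F_0$ of $F$ over $X_0$ has finite measure. Lemma \ref{lem-tempered} (ii), applied to $E\cup gE\cup F_0$, gives $\gamma\in\Gamma\cap U$ with
\[m((E\cup gE)\cap\gamma F_0)<\varepsilon/8.\]
Each of $E$ and $gE$ meets each fiber at most once, so each meets $\gamma(F\setminus F_0)$ in measure less than $\varepsilon/8$. Therefore $E'=E\setminus(\gamma F\cup g^{-1}\gamma F)$ has measure greater than $\varepsilon/2$.

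The element $h=\gamma h_0\gamma^{-1}$ is supported in $J$, so it commutes with $g$. For $1\leq j\leq k$, we have $\Delta(h^j)\subset\gamma F$ by \eqref{eq-conj}, and then $h^jE'\subset\Delta(g)$ by \eqref{eq-comm}. The sets $h^jE'$ are pairwise disjoint, because $\pos(h^jE')\subset\gamma h_0^jI'$. Each of them meets each fiber at most once. If $N(x)$ is the cardinality of the fiber of $\Delta(g)$ over $x$, we conclude that
\[\frac1k\int_X\min\{k,N(x)\}\,d\mu(x)\geq\frac1k\sum_{j=1}^km(h^jE')>\frac\varepsilon2.\]
Since $N$ is finite and $k$ is arbitrary, this contradicts the dominated convergence theorem.
\end{proof}

\subsection{Cross-ratios}

Put $\varphi_x=f_{a_x}\circ\Phi_x$, a covering map from $\bS$ to $\bS$. By \eqref{eq-Phi},
\begin{equation}\label{eq-phi}
\varphi_{g\cdot x}\circ g=f_{a_{g\cdot x}}\circ c(g,x)\circ\Phi_x,
\end{equation}
and $f_{a_{g\cdot x}}\circ c(g,x)$ is a developing map for $c(g,x)^{-1}a_{g\cdot x}$. Propositions \ref{prop-structure} and \ref{prop-local} thus give the following, for a.e.\ $x$.
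\begin{enumerate}
\item[(a)] If $\gamma\in\Gamma$, then $\varphi_{\gamma\cdot x}\circ\gamma\in P\varphi_x$.
\item[(b)] If $g\in G$ is the identity on an open arc $J$, then $\varphi_{g\cdot x}$ agrees on $J$ with an element of $P\varphi_x$.
\end{enumerate}

\begin{prop}\label{prop-mobius}
We have $\varphi_x\in P$ for a.e.\ $x\in X$.
\end{prop}

\begin{proof}
Let $\theta_x$ be the deck transformation of $\varphi_x$ that sends each point to the next point of its fiber. By (a), $\theta_{\gamma\cdot x}=\gamma\theta_x\gamma^{-1}$ for $\gamma\in\Gamma$. Lemma \ref{lem-random} (ii) shows that $\theta_x$ is the identity, so $\varphi_x$ is a homeomorphism.

For a positively ordered quadruple $q$ in $\bS$, let $r_q(x)$ be the cross-ratio of $\varphi_x(q)$, normalized to lie in $(0,1)$. The map $q\mapsto r_q\in L^2(X)$ is continuous, and (a) says that $\gamma r_q=r_{\gamma q}$ for $\gamma\in\Gamma$. An element of $T$ that is trivial near the four points of $q$ is a product of four elements of $T$, each supported in one of the complementary arcs. Each factor is the identity on an open arc containing $q$, and so fixes $r_q$ by (b). By Lemma \ref{lem-mautner}, $r_q$ is $T$-fixed whenever $q$ avoids a certain countable set. By continuity, this holds for all $q$.

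Now consider the closed subgroup
\[R=\{p\in P:r_{pq}=r_q\text{ for all }q\}.\]
It contains $\PSL_2(\Z)$, which lies in both $T$ and $\Gamma$. It is normalized by $\Gamma$, because $\gamma r_q=r_{\gamma q}$. As $\Gamma$ is dense and $P$ is simple, $R=P$. Using countable dense sets of elements $p$ and quadruples $q$, we see that for a.e.\ $x$ all the maps $\varphi_xp\varphi_x^{-1}$, $p\in P$, preserve cross-ratios. That is, $\varphi_xP\varphi_x^{-1}\subset P$.

After composing $\varphi_x$ with an element of $P$, we may assume that it fixes $0$, $1$ and $\infty$. It then conjugates translations of $\R$ to translations, since the non-trivial ones are the elements of $P$ whose only fixed point is $\infty$. So it is additive and increasing on $\R$, and is the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-coupling}]
By Proposition \ref{prop-mobius}, $f_{a_x}$ is a homeomorphism and $\Phi_x=f_{a_x}^{-1}\varphi_x\in\PP$ for a.e.\ $x$. Let $H_1\leq\PP$ be the countable group generated by $H$ and those maps $f_b$, $b\in\cQ$, that are homeomorphisms. Fix $g\in T$ with at least three breakpoints. By \eqref{eq-phi},
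\[\varphi_{g\cdot x}\,g\,\varphi_x^{-1}=f_{a_{g\cdot x}}\,c(g,x)\,f_{a_x}^{-1}\in H_1.\]
The set of breakpoints of the left side is $\varphi_x(\Br g)$. So $\varphi_x$ maps $\Br g$ into the countable set $\bigcup_{h\in H_1}\Br h$. An element of $P$ is determined by the images of three points. Hence $\varphi_x$, and with it $\Phi_x$, takes countably many values outside a null set. Since $\Omega=HX$, the theorem follows.
\end{proof}

\section{Measure equivalence rigidity}

We first record what a countably valued equivariant map implies.

\begin{lem}\label{lem-count}
Let $(\Sigma,m)$ be a coupling of $G\leq\Homeo(\bS)$ and a discrete group $\Lambda$, and let $\rho\colon\Lambda\to\Homeo(\bS)$ be a homomorphism. Suppose that a Borel map $\Phi_0\colon\Sigma\to\Homeo(\bS)$ satisfies $\Phi_0((g,\lambda)x)=\rho(\lambda)\Phi_0(x)g^{-1}$, and that $b=m(\Phi_0^{-1}(\phi))>0$ for some $\phi$. Put $\Lambda_1=\phi^{-1}\rho(\Lambda)\phi$. Then $b$ and $\ker\rho$ are finite, and
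\[[\Lambda_1:\Lambda_1\cap G]\,b\leq m(\Sigma/G),\qquad[G:\Lambda_1\cap G]\,\frac{b}{|\ker\rho|}\leq m(\Sigma/\Lambda).\]
If the $G\times\Lambda$-action is ergodic, both are equalities.
\end{lem}

\begin{proof}
Replacing $\Phi_0$ by $\phi^{-1}\Phi_0$ and conjugating $\rho$, we may assume that $\phi=1$. The fibers of $\Phi_0$ over the points of $\Lambda_1G$ all have measure $b$. The fibers over representatives of the cosets in $\Lambda_1G/G$ form a fundamental domain for $G$ in the invariant set $\Sigma'=\Phi_0^{-1}(\Lambda_1G)$. This gives the first inequality and shows that $b<\infty$.

The group $\ker\rho$ preserves the fiber $\Phi_0^{-1}(1)$ and has a fundamental domain in it, so it is finite. Taking a fundamental domain for $\ker\rho$ in the fiber over one representative of each coset in $\Lambda_1\backslash\Lambda_1G$, we get a fundamental domain for $\Lambda$ in $\Sigma'$. This gives the second inequality. In the ergodic case $\Sigma'$ is conull.
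\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $\Sigma$ be a coupling of $G$ and $\Lambda$. The quotient of $\Sigma\times\Sigma$ by the diagonal action of $\Lambda$ is a coupling of $G$ with itself. By Theorem \ref{thm-coupling}, there is a countably valued Borel map $F\colon\Sigma\times\Sigma\to\Homeo(\bS)$ with
\[F((g,\lambda)x,(g',\lambda)y)=g'F(x,y)g^{-1}\]
almost everywhere. The map $(x,y,z)\mapsto F(x,z)^{-1}F(y,z)F(x,y)$ is invariant under the diagonal action of $\Lambda$ and under the actions of $G$ on $y$ and on $z$. The quotient of $\Sigma^3$ by these actions has finite measure. The action of $G$ on $x$ preserves that measure and changes the map by conjugation. By Lemma \ref{lem-random} (ii),
\[F(x,z)=F(y,z)F(x,y)\quad\text{for a.e. }(x,y,z).\]

By Fubini's theorem we can fix $z$ so that $\Phi_0(x)=F(x,z)$ satisfies $\Phi_0(gx)=\Phi_0(x)g^{-1}$ and $F(x,y)=\Phi_0(y)^{-1}\Phi_0(x)$ almost everywhere. For $\lambda\in\Lambda$, the identity $F(\lambda x,\lambda y)=F(x,y)$ then reads
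\[\Phi_0(\lambda x)\Phi_0(x)^{-1}=\Phi_0(\lambda y)\Phi_0(y)^{-1}.\]
So this expression is essentially a constant $\rho(\lambda)$, and $\rho$ is a homomorphism. As $\Phi_0$ is countably valued, it has a fiber of positive measure. Lemma \ref{lem-count} shows that a conjugate of $\rho$ has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-lodha}]
Superrigidity follows from Theorem \ref{thm-main} and Lemma \ref{lem-examples}. An orbit equivalence as in the statement makes the common orbit relation into an ergodic coupling $\Sigma$ of $S$ and $\Lambda$ with $m(\Sigma/S)=m(\Sigma/\Lambda)$. The given actions are those of $S$ on $\Sigma/\Lambda$ and of $\Lambda$ on $\Sigma/S$ (see \cite[Section 3]{furman2}).

Take $\rho$ and $\Phi_0$ as in the last proof, normalized so that $\Sigma_1=\Phi_0^{-1}(1)$ has positive measure. Since $S$ has no proper subgroup of finite index, $S\leq\rho(\Lambda)$. The equalities in Lemma \ref{lem-count} give $[\rho(\Lambda):S]\,|\ker\rho|=1$. So $\rho$ is an isomorphism onto $S$, and $\Sigma_1$ is a fundamental domain for both groups. Both given actions are thereby identified with the action of $\{(\rho(\lambda),\lambda):\lambda\in\Lambda\}$ on $\Sigma_1$.
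\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-class}]
Superrigidity again follows from Theorem \ref{thm-main} and Lemma \ref{lem-examples}. Suppose that $G(A)$ and $G(B)$ are measure equivalent. By Theorem \ref{thm-coupling} and Lemma \ref{lem-count}, there are a piecewise projective homeomorphism $\phi$ and a normal subgroup $G_1$ of finite index in $G(A)$ with $\phi G_1\phi^{-1}\leq G(B)$. Since $T$ is infinite and simple, $T\leq G_1$. So $N=G_1\cap\PSL_2(A)$ is a normal subgroup of $\PSL_2(A)$ containing $\PSL_2(\Z)$. In particular it is dense in $P$.

Choose an open arc $I$ on which $\phi$ agrees with some $p\in\mathrm{PGL}_2(\R)$. If $\gamma\in N$ and $\gamma I\cap I\neq\emptyset$, then $\phi\gamma\phi^{-1}$ agrees with $p\gamma p^{-1}$ on an open set, so $p\gamma p^{-1}\in\PSL_2(B)$. These elements $\gamma$ generate $N$, because they include all elements of $N$ near $1$, and $N$ is dense in a connected group. Hence all elements of $N$ have trace in $B$.

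For $a\in A$, the group $N$ contains
\[n=\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\1&1\end{pmatrix}\begin{pmatrix}1&-a\\0&1\end{pmatrix}=\begin{pmatrix}1+a&-a^2\\1&1-a\end{pmatrix}.\]
The traces of $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)n$ and $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)n$ are $2-a^2$ and $4+a-a^2$. Both lie in $B$, so $a\in B$. Thus $A\subset B$, and $A=B$ by symmetry.
\end{proof}

\section{Lattice embeddings}

\begin{proof}[Proof of Theorem \ref{thm-lattice}]
With Haar measure and the action $(g,h)x=hxg^{-1}$, the group $\mathbf{G}$ is a coupling of $G$ with itself. Let $\Phi$ be given by Theorem \ref{thm-coupling}, and let $C\leq\Homeo(\bS)$ be a countable subgroup containing its essential values. The map
\[(x,y)\mapsto\Phi(x^{-1})^{-1}\Phi(x^{-1}y)\Phi(y)^{-1}\]
descends to $(\mathbf{G}/G)\times(\mathbf{G}/G)$, and the diagonal left action of $G$ changes it by conjugation. It is trivial by Lemma \ref{lem-random} (ii). So $\Phi$ is multiplicative almost everywhere. By \cite[Theorems B.2, B.3]{zimmer}, it agrees almost everywhere with a continuous homomorphism $\Phi_0$ from $\mathbf{G}$ to the discrete group $C$.

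Equivariance gives $\Phi_0(g)=g$ for $g\in G$. Thus $K=\ker\Phi_0$ is an open normal subgroup with $K\cap G=\{1\}$. It embeds in $\mathbf{G}/G$, so it has finite Haar measure and is compact. Finally, $KG$ is an open subgroup containing a lattice, so it has finite index.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bfs} U. Bader, A. Furman and R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, Invent. Math. 194 (2013).

\bibitem{bhv} B. Bekka, P. de la Harpe and A. Valette, Kazhdan's property (T), Cambridge University Press, 2008.

\bibitem{borel} A. Borel, Some finiteness properties of adele groups over number fields, Publ. Math. IH\'ES 16 (1963).

\bibitem{bg} E. Breuillard and T. Gelander, On dense free subgroups of Lie groups, J. Algebra 261 (2003).

\bibitem{bm} M. Burger and S. Mozes, Lattices in product of trees, Publ. Math. IH\'ES 92 (2000).

\bibitem{cfp} J. W. Cannon, W. J. Floyd and W. R. Parry, Introductory notes on Richard Thompson's groups, Enseign. Math. 42 (1996).

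\bibitem{ck} I. Chifan and Y. Kida, OE and W$^*$ superrigidity results for actions by surface braid groups, Proc. Lond. Math. Soc. 111 (2015).

\bibitem{cornulier} Y. Cornulier, Commensurating actions for groups of piecewise continuous transformations, preprint, 2018.

\bibitem{furman1} A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, Ann. of Math. 150 (1999).

\bibitem{furman2} A. Furman, Orbit equivalence rigidity, Ann. of Math. 150 (1999).

\bibitem{furman3} A. Furman, Mostow--Margulis rigidity with locally compact targets, Geom. Funct. Anal. 11 (2001).

\bibitem{gromov} M. Gromov, Asymptotic invariants of infinite groups, Geometric group theory, Vol. 2, Cambridge University Press, 1993.

\bibitem{gh} V. Guirardel and C. Horbez, Measure equivalence rigidity of ${\rm Out}(F_N)$, arXiv:2103.03696.

\bibitem{hh} C. Horbez and J. Huang, Measure equivalence rigidity among the Higman groups, arXiv:2206.00884.

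\bibitem{kesten} H. Kesten, Symmetric random walks on groups, Trans. Amer. Math. Soc. 92 (1959).

\bibitem{kida} Y. Kida, Measure equivalence rigidity of the mapping class group, Ann. of Math. 171 (2010).

\bibitem{kida2} Y. Kida, Rigidity of amalgamated free products in measure equivalence, J. Topol. 4 (2011).

\bibitem{lodha} Y. Lodha, A finitely presented infinite simple group of homeomorphisms of the circle, J. Lond. Math. Soc. 100 (2019); arXiv:1710.06220.

\bibitem{lmt} Y. Lodha, N. Matte Bon and M. Triestino, Property FW, differentiable structures and smoothability of singular actions, J. Topol. 13 (2020).

\bibitem{monod1} N. Monod, Groups of piecewise projective homeomorphisms, Proc. Natl. Acad. Sci. USA 110 (2013).

\bibitem{monod2} N. Monod, Lamplighters and the bounded cohomology of Thompson's group, Geom. Funct. Anal. 32 (2022); arXiv:2112.13741.

\bibitem{ms} N. Monod and Y. Shalom, Orbit equivalence rigidity and bounded cohomology, Ann. of Math. 164 (2006).

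\bibitem{rubin} M. Rubin, On the reconstruction of topological spaces from their groups of homeomorphisms, Trans. Amer. Math. Soc. 312 (1989).

\bibitem{shalom} Y. Shalom, Rigidity of commensurators and irreducible lattices, Invent. Math. 141 (2000).

\bibitem{wz} D. Witte and R. J. Zimmer, Actions of semisimple Lie groups on circle bundles, Geom. Dedicata 87 (2001).

\bibitem{zimmer} R. J. Zimmer, Ergodic theory and semisimple groups, Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
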